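# Optimal bounds in Freiman's theorem and Marton's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite subset of an abelian group with $|A+A|\le K|A|$. We prove that $A$ is covered by $K^{O(1)}$ translates of a coset progression of rank $O(\log K)$ and size $K^{O(\log\log K)}|A|$. The exponent $\log\log K$ cannot be improved, even in $\mathbb Z$. If the group has exponent $m$, we prove that $A$ is covered by $K^{O(1)}$ cosets of a subgroup of size $K^{O(\log m)}|A|$. This improves the exponent $O(m^3)$ in Marton's conjecture to the optimal $O(\log m)$. Both upper bounds come from one entropy theorem: small doubling implies polynomial growth at every scale, after a loss that is only polynomial in $K$.

## 1. Introduction

Structure theorems for additive energies, from Balog–Szemerédi–Gowers to those of Shkredov [Sh], describe a set in terms of pieces of small doubling. Turning these pieces into algebraic objects requires Freiman's theorem. This paper concerns the bounds in that theorem.

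A *coset progression* of rank $d$ in an abelian group $G$ is a set
$$P=H+\{a_1x_1+\dots+a_dx_d:\ a_i\in\mathbb Z,\ |a_i|\le N_i\},$$
where $H$ is a finite subgroup and the $N_i$ are positive integers. Its *volume* is $|H|\prod(2N_i+1)$, which is at least $|P|$. If $H=\{0\}$ we call $P$ a *progression*. Implied constants are absolute, and logarithms are natural.

### Previous results

Suppose $|A+A|\le K|A|$. Freiman [Fr] in $\mathbb Z$, and Green and Ruzsa [GR] in general, showed that $A$ lies in a coset progression of rank $O_K(1)$ and size $O_K(|A|)$, up to translation. After work of Ruzsa, Chang, Schoen, Sanders and Konyagin (see [Sa]), the best results known to us are the following.

* **General groups.** Raghavan [Ra], with an optimisation due to Yip, covers $A$ by $K^{O(\log\log K)}$ translates of a *convex* coset progression of rank $O(\log K\log\log K)$ and size $K^{O(\log\log K)}|A|$. In a convex progression, the box of coefficients is replaced by any symmetric convex body.
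* **Exponent $m$.** Gowers, Green, Manners and Tao [GGMT1, GGMT2] proved Marton's conjecture: $A$ is covered by $(2K)^{O(m^3)}$ cosets of a subgroup of size at most $|A|$.
* **Dimension.** If $A\subset\mathbb Z^D$, a $K^{-O(1)}$ proportion of $A$ has affine dimension $O(\log K)$ [GMT, GGMT1]. This gives no size bound, and says nothing when $D=1$.
* **An obstruction.** Lovett and Regev [LR] showed that progressions in $\mathbb R^n$ cannot achieve rank $O(\log K)$, size $K^{O(1)}|A|$ and $K^{O(1)}$ translates simultaneously.

### New results

Throughout, $A$ is finite and nonempty.

**Theorem 1.** *Let $A$ be a subset of an abelian group with $|A+A|\le K|A|$, where $K\ge3$. Then $A$ is covered by $K^{O(1)}$ translates of a coset progression of rank $O(\log K)$ and volume at most $K^{O(\log\log K)}|A|$.*

**Theorem 2.** *Suppose $mG=\{0\}$, where $m\ge2$, and let $A\subset G$ satisfy $|A+A|\le K|A|$. Then $A$ is covered by $K^{O(1)}$ cosets of a subgroup of size at most $K^{O(\log m)}|A|$. It is also covered by $(2K)^{O(\log m)}$ cosets of a subgroup of size at most $|A|$.*

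**Theorem 3.** *There is $c>0$ such that the following holds for all large $K$, with $F=c\log K\log\log K$. Some $A\subset\mathbb Z$ with $|A+A|\le K|A|$ cannot be covered by $e^F$ translates of a progression of rank at most $F$ and cardinality at most $e^F|A|$.*

In Theorem 1, the rank and the number of translates are those predicted by the polynomial Freiman–Ruzsa conjecture. By Theorem 3, the size bound is optimal up to the constant in the exponent, even if the other two bounds are substantially relaxed. We do not prove the remaining assertion of that conjecture, that allowing convex progressions reduces the size to $K^{O(1)}|A|$.

The exponent $\log m$ in Theorem 2 is also optimal. Take $A=\{0,\dots,a-1\}^d\subset\mathbb F_p^d$ with $a=\lfloor\sqrt p\rfloor$, and $K=2^d$. A subspace of size at most $|A|$ has dimension at most $d/2$, so each of its cosets contains at most $a^{d/2}$ points of $A$. Hence $a^{d/2}=K^{\Omega(\log p)}$ cosets are needed.

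Theorem 1 and the Balog–Szemerédi–Gowers theorem give an energy version. If $A$ has additive energy at least $|A|^3/K$, then $K^{-O(1)}|A|$ of its elements lie in one translate of a coset progression as in Theorem 1.

Both upper bounds rest on the next theorem. Write $\mathbb H$ for Shannon entropy and $S_nX$ for a sum of $n$ independent copies of $X$. For independent $X,Y$ put
$$d(X,Y)=\mathbb H(X+Y)-\tfrac12\mathbb H(X)-\tfrac12\mathbb H(Y),\qquad k(X)=\mathbb H(S_2X)-\mathbb H(X).$$

**Theorem 4.** *For every finitely supported random variable $T$ in an abelian group, there is $Z$ with $d(Z,T)\ll k(T)$ and*
$$\mathbb H(S_nZ)-\mathbb H(Z)\ll k(T)\log n\qquad\text{for all }n\ge2.$$

For comparison, when $T$ is uniform on $A$, [Ra] obtains such growth for $n\le(\log K)^{O(1)}$ at distance $O(\log K\log\log K)$.

### Method

We minimise the functional of [GGMT1] and keep only one property of the minimiser, a strong data-processing inequality that we call *stability*. Stability is preserved by sums and dilations. It therefore passes from $X$ to the binary expansion $X_0+2X_1+\dots+2^{J-1}X_{J-1}$, which is nearly unchanged by dilation by $2$. The central step, Proposition 10, shows that for a stable variable with this self-similarity, taking sums reduces the doubling by a constant factor. The resulting geometric decay gives Theorem 4.

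The use of row and column sums together with the entropic Balog–Szemerédi–Gowers lemma comes from [GGMT1, GGMT2]. Lemmas 6 and 8 build on Raghavan's growth argument, and Lemma 6 resembles Petridis's lemma [Pe]. Binary expansions were used for sums of dilates by Bukh [Bu]. The Fourier step follows [Sa, Ra]. Theorem 3 uses the example of [LR] and, like that paper, a reverse Minkowski theorem.

## 2. Entropy preliminaries

All random variables are finitely supported. Summands are independent unless a joint law is specified. We write $a\cdot X$ for a dilate and $\mathbb I$ for mutual information. Put
$$\Delta(X,Y)=\mathbb H(X+Y)-\mathbb H(Y)=\mathbb I(X;X+Y)\ge0.$$
Then $\Delta(X,Y)+\Delta(Y,X)=2d(X,Y)$, so $|\mathbb H(X)-\mathbb H(Y)|\le2d(X,Y)$. We use four standard facts.

**(E1)** $\Delta(X,Y+W)\le\Delta(X,Y)$, by data processing. It follows that $\Delta(X+X',Y)\le\Delta(X,Y)+\Delta(X',Y)$, and that $\mathbb H(S_nX)$ is concave in $n$.

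**(E2)** $\Delta(\varphi X,\varphi Y)\le\Delta(X,Y)$ for every homomorphism $\varphi$, again by data processing.

**(E3)** Let $X_1,\dots,X_s$ have *any* joint law. Let $Y_1,\dots,Y_s$ be independent of each other and of the $X_i$. Then
$$\Delta\Big(\sum X_i,\sum Y_i\Big)\le\sum\Delta(X_i,Y_i).$$
Indeed, the left side is at most $\mathbb I((X_i)_i;(X_i+Y_i)_i)=\mathbb H((X_i+Y_i)_i)-\sum\mathbb H(Y_i)$.

**(E4)** (Entropic Balog–Szemerédi–Gowers; see [GGMT1].) For any joint law of $(U,V)$, with $\Sigma=U+V$,
$$\mathbb E_s\,k(U\mid\Sigma=s)\le3\,\mathbb I(U;V)+2\mathbb H(\Sigma)-\mathbb H(U)-\mathbb H(V).$$
To see this, take copies $(U_1,V_1),(U_2,V_2)$ that are conditionally independent given their common sum $\Sigma$. Put $D=U_1-V_2=U_2-V_1$. Submodularity gives
$$\mathbb H(D)\le\mathbb H(U_1,D)+\mathbb H(V_1,D)-\mathbb H(U_1,V_1,D)\le2\,\mathbb I(U;V)+\mathbb H(\Sigma).$$
The left side of (E4) equals $\mathbb H(D\mid\Sigma)-\mathbb H(U,V)+\mathbb H(\Sigma)$, and the claim follows.

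We also use Ruzsa's covering lemma [TV]: a finite set $A$ is covered by $|A+B|/|B|$ translates of $B-B$.

## 3. Stable random variables

**Definition.** A pair $(X,Y)$ of independent variables in an abelian group is *$\eta$-stable* if
$$\mathbb I(X+Y;U,V)\le\left(\tfrac12+\eta\right)\big(\mathbb I(X;U)+\mathbb I(Y;V)\big)$$
for all auxiliary variables $U,V$ such that $(X,U)$ is independent of $(Y,V)$. A variable $Z$ is *$\eta$-stable* if a pair of independent copies of $Z$ is $\eta$-stable.

**Lemma 5.** *Independent products and homomorphic images of $\eta$-stable pairs are $\eta$-stable. Hence integer linear combinations of independent $\eta$-stable variables are $\eta$-stable. Also, if the pair $(X,Y)$ is $\eta$-stable, then so is the variable $X+Y$.*

*Proof.* For an image $(\varphi X,\varphi Y)$, realise $U$ so that it is conditionally independent of $X$ given $\varphi X$, and do the same for $V$. Then $\mathbb I(X;U)=\mathbb I(\varphi X;U)$, and likewise for $Y$. Data processing gives the claim.

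For a product $((X_1,X_2),(Y_1,Y_2))$, the chain rule gives
$$\mathbb I(X_1+Y_1,X_2+Y_2;U,V)\le\mathbb I(X_1+Y_1;U,V)+\mathbb I(X_2+Y_2;(U,X_1),(V,Y_1)).$$
Apply stability to both terms. Then use $\mathbb I(X_1;U)+\mathbb I(X_2;U,X_1)=\mathbb I(X_1,X_2;U)$ and its analogue for $Y$.

For the last assertion, apply the addition map to the product of $(X,Y)$ and $(Y,X)$. ∎

**Lemma 6.** *If $Z$ is $\eta$-stable and $T$ is arbitrary, then*
$$\Delta(S_2Z,S_2T)\le(1+2\eta)\Delta(Z,T).$$
*Equivalently, $k(Z+T)\le k(T)+2\eta\Delta(Z,T)$. In particular, $k(S_2Z)\le(1+2\eta)k(Z)$.*

*Proof.* Take independent copies and put $U=Z+T$ and $V=Z'+T'$. Then
$$\Delta(S_2Z,S_2T)=\mathbb I(Z+Z';U+V)\le\mathbb I(Z+Z';U,V)\le(1+2\eta)\Delta(Z,T).\qquad∎$$

**Lemma 7.** *Given $T,W$ and $\eta>0$, put $D=k(T)+4\eta\,d(T,W)$. There are independent $X,Y$, supported on $\operatorname{supp}T$, such that $Z=X+Y$ is $\eta$-stable and*
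$$k(Z)\le2D,\qquad d(X,W)\le\frac D{2\eta},\qquad d(Z,W)\le\frac D{2\eta}+2D.$$

*Proof.* By compactness, choose laws on $\operatorname{supp}T$ minimising
$$d(X,Y)+2\eta\,d(X,W)+2\eta\,d(Y,W).$$
The minimum is at most $D$. Given $U,V$ as in the definition, let $X_u,Y_v$ be the conditioned variables. Then
$$\mathbb E\,d(X_u,Y_v)=d(X,Y)-\mathbb I(X+Y;U,V)+\tfrac12\mathbb I(X;U)+\tfrac12\mathbb I(Y;V).$$
Also $\mathbb E\,d(X_u,W)\le d(X,W)+\frac12\mathbb I(X;U)$, and likewise for $Y$. Each $(X_u,Y_v)$ is a competitor, so averaging shows that $(X,Y)$ is $\eta$-stable. By Lemma 5, so is $Z$.

Finally, (E1) gives $k(Z)\le2d(X,Y)$ and $d(Z,W)\le d(X,W)+\Delta(Y,X)$. ∎

The next lemma says that a stable variable grows slowly if it is close to any variable of small doubling.

**Lemma 8.** *Let $j\ge1$ be an integer, and let $W$ be $\eta$-stable with $\eta\le1/j$. For every $T$,*
$$\mathbb H(S_{2^j}W)-\mathbb H(W)\ll d(T,W)+jk(T).$$

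*Proof.* Call the right side $R$. Lemma 7 with parameter $1/j$ gives a $(1/j)$-stable $Z$ with $k(Z)\ll R/j$ and $d(Z,W)\ll R$. Iterating Lemma 6 gives
$$\mathbb H(S_{2^j}Z)\le\mathbb H(Z)+e^2jk(Z),\qquad \Delta(S_{2^j}W,S_{2^j}Z)\le e^2\Delta(W,Z).$$
The sum of the two left sides is at least $\mathbb H(S_{2^j}W)$. The sum of the two right sides is at most $\mathbb H(W)+O(R)$. ∎

**Lemma 9.** *Let $Z$ be $\eta$-stable and put $k_j=k(S_{2^j}Z)$. Suppose that $(1+2\eta)k_j-k_{j+1}\le\delta$ for $0\le j\le q-2$. Arrange $2^q$ independent copies of $Z$ in an $a\times b$ array, where $a,b\ge2$. Let $\mathbf R$ and $\mathbf C$ be the vectors of row and column sums, and let $S$ be the total. Then $\mathbb I(\mathbf R;\mathbf C\mid S)\le2^q\delta$.*

*Proof.* Let $c_n(a,b)$ be the same quantity for entries distributed as $S_nZ$. We show that
$$c_n(a,b)\le(a-1)(b-1)\delta$$
whenever $n,a,b$ are powers of two with $a,b\ge2$ and $nab\le2^q$.

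Suppose $a=b=2$ and $n=2^j$. Apply stability to the two entries of the first column, with $U=R_1$ and $V=R_2$. This gives $\mathbb I(C_1;R_1,R_2)\le(1+2\eta)k_j$. Subtracting $\mathbb I(C_1;S)=k_{j+1}$ gives $c_n(2,2)\le\delta$.

If $a\ge4$, split the array into upper and lower halves, with totals $t_1,t_2$. Then
$$c_n(a,b)=\mathbb I(t_1;\mathbf C\mid S)+\mathbb I(\mathbf R;\mathbf C\mid t_1,t_2)\le c_{na/2}(2,b)+2c_n(a/2,b).$$
For the inequality, replace $\mathbf C$ in the second term by the column sums of the two independent halves. Induction on $ab$, using the symmetry between rows and columns, completes the proof. ∎

## 4. Self-similarity forces the doubling to fall

**Proposition 10.** *There are absolute constants $\varepsilon,\eta\in(0,1/2)$ and $j_0\in\mathbb N$, with $(1+2\eta)^{j_0}\le2$, such that the following holds. Let $Z$ be $\eta$-stable, and suppose that*
$$\mathbb H(V+2^b\cdot Z)\le\mathbb H(V+Z)+\varepsilon k(Z)\tag{1}$$
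*for all $0\le b\le j_0$ and all $V$ independent of $Z$. Then $k(S_{2^j}Z)\le(1-\varepsilon)k(Z)$ for some $1\le j\le j_0$.*

*Proof.* Let $\ell$ be a large power of two, to be fixed at the end. Implied constants in this proof do not depend on $\ell$. Set
$$q=2^\ell,\qquad N=2^q,\qquad j_0=2q,\qquad \varepsilon=\frac1{2\ell N},$$
and choose $\eta>0$ with $(1+2\eta)^{j_0}\le1+\varepsilon$.

Write $k_j=k(S_{2^j}Z)$ and $\kappa=k_0$. If $\kappa=0$, Lemma 6 gives the conclusion. So suppose that $\kappa>0$ and that the conclusion fails. Then
$$(1-\varepsilon)\kappa\le k_j\le(1+2\eta)^j\kappa\le(1+\varepsilon)\kappa\qquad(0\le j\le j_0).\tag{2}$$

Let $Z_\omega$, for $\omega\in\{0,1\}^q$, be independent copies of $Z$, and put $S=\sum Z_\omega$. Let $W$ be an independent copy of $S$. For $0\le i\le\ell$ define
$$P_i=\sum_\omega(\omega_1+\dots+\omega_{2^i})\cdot Z_\omega .$$

*Step 1: each $P_i$ satisfies*
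$$\mathbb H(P_i+W)\le\mathbb H(W)+O(\kappa\log\ell).\tag{3}$$

Expand the coefficients in binary to write $P_i=\sum_{b=0}^{\ell}2^b\cdot Q_b$. Each $Q_b$ is the sum of a subset of the $Z_\omega$, and the $Q_b$ may be dependent. Put $M=2\ell$. Applying (1) to the summands of $Q_b$ one at a time gives
$$\Delta(2^b\cdot Q_b,S_MW)\le\Delta(W,S_MW)+N\varepsilon\kappa.$$
By concavity and (2), $\Delta(W,S_MW)\le\frac2Mk(S_{M/2}W)\le4\kappa/M$. Also $N\varepsilon=1/M$. Thus (E3) and (E1) give
$$\Delta(P_i,S_{M^2}W)\le(\ell+1)\frac{5\kappa}M\le5\kappa.$$
Hence $\mathbb H(P_i+W)\le\mathbb H(S_{M^2}W)+5\kappa$, and (3) follows from (2).

*Step 2: a variable of small doubling close to $W$.*

For $i<\ell$ put $P_i'=P_{i+1}-P_i$. Permuting coordinates shows that $(P_i',S)$ and $(P_i,S)$ have the same law.

Arrange the $Z_\omega$ in an array whose rows are indexed by the first $2^i$ coordinates of $\omega$ and whose columns are indexed by the others. Then $P_i$ is a function of the row sums, and $P_i'$ is a function of the column sums. By (2), Lemma 9 applies with $\delta=2\varepsilon\kappa$. Therefore
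$$\mathbb I(P_i;P_i'\mid S)\le2N\varepsilon\kappa=\kappa/\ell.\tag{4}$$

Put $h_i=\mathbb H(P_i\mid S)$. Then $h_0=\mathbb H(W)-2k_{q-1}$, and (4) gives $h_{i+1}\ge\mathbb H(P_i\mid P_i',S)\ge h_i-\kappa/\ell$. Together with (3), this shows that
$$\mathbb H(W)-5\kappa\le h_i\le\mathbb H(W)+O(\kappa\log\ell)\qquad(0\le i\le\ell).$$
So we can fix $i<\ell$ with $h_{i+1}-h_i\le O(\kappa\log\ell/\ell)$.

Let $T$ be $P_i$ conditioned on a value of $(S,P_{i+1})$, and average over this value. By (E4), applied conditionally on $S$, and by (4),
$$\mathbb E\,k(T)\le3\kappa/\ell+2(h_{i+1}-h_i)\le O(\kappa\log\ell/\ell).$$
Moreover,
$$\mathbb E\,\mathbb H(T)=\mathbb H(P_i,P_i'\mid S)-h_{i+1}\ge2h_i-h_{i+1}-\kappa/\ell\ge\mathbb H(W)-O(\kappa\log\ell).$$
Finally, $\mathbb E\,\mathbb H(T+W)\le\mathbb H(P_i+W)$, which is bounded by (3). Thus some choice of $T$ satisfies
$$d(T,W)+\ell k(T)\ll\kappa\log\ell.$$

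*Step 3: contradiction.*

The variable $W$ is $\eta$-stable, and $\eta\le1/\ell$. Lemma 8 and (2) give
$$\frac{\ell\kappa}2\le\sum_{j=q}^{q+\ell-1}k_j=\mathbb H(S_{2^\ell}W)-\mathbb H(W)\ll\kappa\log\ell.$$
This is false when $\ell$ is a sufficiently large absolute constant. ∎

From now on $\varepsilon,\eta,j_0$ are fixed, and *stable* means $\eta$-stable.

## 5. Polynomial growth and bounded torsion

For independent copies $X_i$ of $X$, define
$$E_JX=X_0+2\cdot X_1+\dots+2^{J-1}\cdot X_{J-1}.$$
The sequence $\mathbb H(E_JX)$ is concave in $J\ge1$. Indeed, its increments are $\Delta(2^J\cdot X,E_JX)$, and by (E1) and (E2),
$$\Delta(2^{J+1}\cdot X,E_{J+1}X)\le\Delta(2^{J+1}\cdot X,\,2\cdot E_JX)\le\Delta(2^J\cdot X,E_JX).$$
By (E3), $\Delta(2\cdot X,S_2X)\le2k(X)$, so the first increment is at most $3k(X)$. Hence
$$\mathbb H(E_JX)-\mathbb H(X)\le3Jk(X).\tag{5}$$

**Proposition 11.** *Put $c_0=\varepsilon/(16j_0)$. If $X$ is stable, $J\ge2$ and $0\le t\le c_0J$, then*
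$$\mathbb H(S_{2^t}E_JX)-\mathbb H(X)\ll k(X)+\mathbb H(E_JX)-\mathbb H(X).$$

*Proof.* Put $Z_j=S_{2^j}E_JX$, $k_j=k(Z_j)$ and $g_j=\mathbb H(Z_j)-\mathbb H(X)$. Every $Z_j$ is stable. Lemma 6, applied to $E_JX=2\cdot E_{J-1}X+X$, gives $k_0\le k(X)+2\eta g_0$.

Fix $j\le t$ and $b\le j_0$, and write $X'=S_{2^j}X$. Then $Z_j$ has the law of $E_JX'$, so $Z_j$ and $2^b\cdot Z_j$ each occur as a partial sum of $E_{J+b}X'$. For any independent $V$, (E1) and concavity give
$$\begin{aligned}\mathbb H(V+2^b\cdot Z_j)&\le\mathbb H(V+E_{J+b}X')\\&\le\mathbb H(V+Z_j)+\mathbb H(E_{J+b}X')-\mathbb H(E_JX')\\&\le\mathbb H(V+Z_j)+\frac{bg_j}{J-1}.\end{aligned}$$
The last term is at most $\delta:=2j_0g_t/J$. So Proposition 10 applies to $Z_j$ whenever $j\le t$ and $k_j\ge\delta/\varepsilon$.

Define indices $0=a_0<a_1<\cdots$ as follows, stopping on reaching or passing $t$.

* If $k_{a_r}<\delta/\varepsilon$, put $a_{r+1}=a_r+1$.
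* Otherwise choose $a_{r+1}\le a_r+j_0$ with $k_{a_{r+1}}\le(1-\varepsilon)k_{a_r}$.

By Lemma 6, $k_j\le2k_{a_r}$ for $a_r\le j\le a_{r+1}$. By induction, $k_{a_r}\le\max\{(1-\varepsilon)^rk_0,\,2\delta/\varepsilon\}$. Consequently
$$g_t=g_0+\sum_{j<t}k_j\le g_0+\frac{2j_0k_0}\varepsilon+\frac{4t\delta}\varepsilon\le g_0+\frac{2j_0k_0}\varepsilon+\frac{g_t}2.$$
Rearranging proves the proposition. ∎

**Corollary 12.** *If $X$ is stable, then $\mathbb H(S_nX)-\mathbb H(X)\ll k(X)\log n$ for all $n\ge2$.*

*Proof.* Take $t=\lceil\log_2n\rceil$ and $J=\lceil t/c_0\rceil$. Then $S_nX$ is a summand of $S_{2^t}E_JX$. Apply Proposition 11 and (5). ∎

**Proof of Theorem 4.** Apply Lemma 7 with $W=T$, and then Corollary 12. ∎

**Corollary 13.** *Let $X$ be stable in a group $G$ with $mG=\{0\}$. Let $H$ be the subgroup generated by $\operatorname{supp}X-\operatorname{supp}X$. Then*
$$\log|H|\le\mathbb H(X)+O(k(X)\log m).$$

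*Proof.* Put $\kappa=k(X)$, let $J\ge2$, and set $n=Jm$. By Corollary 12 and concavity, $\Delta(X,S_nX)\ll\kappa(\log n)/n$. Each dilate $2^j\cdot X$ equals $a\cdot X$ for some $0\le a<m$. Thus (E3) and (E1) give
$$\Delta(2^j\cdot X,S_{mn}X)\le m\,\Delta(X,S_nX).$$
Summing over $j<J$ gives $\Delta(E_JX,S_{mn}X)\ll\kappa\log n$. Applying Corollary 12 to $S_{mn}X$, we obtain
$$\mathbb H(E_JX)-\mathbb H(X)\ll\kappa\log(Jm).$$

By Proposition 11, the same bound holds for $S_{2^t}E_JX$ with $t=\lfloor c_0J\rfloor$. Take $J=\lceil C\log m\rceil$, where $C$ is a large absolute constant. By pigeonholing over $j<t$, some $X^{(1)}=S_{2^j}E_JX$ satisfies
$$k(X^{(1)})\le\kappa/2,\qquad\mathbb H(X^{(1)})\le\mathbb H(X)+O(\kappa\log m).$$

The variable $X^{(1)}$ is stable and has $X$ as a summand, so we can iterate. Summing a geometric series, we obtain variables $X^{(i)}$, each having $X$ as a summand, with $k(X^{(i)})\le2^{-i}\kappa$ and $\mathbb H(X^{(i)})\le\mathbb H(X)+O(\kappa\log m)$. For every $s\ge1$,
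$$\mathbb H(S_sX)\le\mathbb H(S_sX^{(i)})\le\mathbb H(X)+O(\kappa\log m)+s2^{-i}\kappa.$$
Let $i\to\infty$ and then $s\to\infty$. The group $H$ is finite, and for $x_0\in\operatorname{supp}X$ the walk $S_s(X-x_0)$ converges to the uniform law on $H$. Hence $\mathbb H(S_sX)\to\log|H|$. ∎

Now suppose $|A+A|\le K|A|$, and let $U_A$ be uniform on $A$. Then $k(U_A)\le\log K$. Lemma 7 with $T=W=U_A$ gives $X,Y$ supported on $A$ such that $Z=X+Y$ is stable and
$$k(Z)\ll\log K,\qquad\mathbb H(X)\ge\log|A|-O(\log K),\qquad\mathbb H(U_A+Z)\le\log|A|+O(\log K).\tag{6}$$

**Proof of Theorem 2.** Put $A'=\operatorname{supp}X$, so that $|A'|\ge K^{-O(1)}|A|$. Corollary 13, applied to $Z$, gives a subgroup $H\supset A'-A'$ with $|H|\le K^{O(\log m)}|A|$. By Ruzsa's lemma, $A$ is covered by $K|A|/|A'|\le K^{O(1)}$ cosets of $H$.

If $|H|>|A|$, a composition series of $H$ contains a subgroup of size in $(|A|/m,|A|]$. Splitting the cosets of $H$ into cosets of this subgroup gives the second assertion. ∎

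## 6. Proof of Theorem 1

We need the following result of van Hintum and Keevash [vHK], for which we include a short proof.

**Lemma 14.** *Let $\Lambda$ be a lattice of rank $d\ge1$, and let $\Omega$ be a symmetric convex body in its span. Then $\Lambda\cap\Omega$ lies in a progression in $\Lambda$ of rank at most $d$ and volume at most $(3d^4)^d|\Lambda\cap\Omega|$.*

*Proof.* By John's theorem, choose a Euclidean norm whose unit ball lies between $\Omega$ and $\sqrt d\,\Omega$. Let $v_i$ be independent lattice vectors realising the successive minima $\lambda_i$. The sums $\sum a_iv_i$ with $|a_i|\le1/(d^2\lambda_i)$ lie in $\Omega$. Hence
$$|\Lambda\cap\Omega|\ge\prod_i\max\{1,1/(d^2\lambda_i)\}.$$
The dual lattice has a Mahler basis $w_1,\dots,w_d$ with $|w_i|\le d\lambda_i(\Lambda^*)$. Banaszczyk's inequality [Ba] states that $\lambda_i(\Lambda^*)\lambda_{d+1-i}\le d$. So, in the basis of $\Lambda$ dual to $(w_i)$, the $i$th coordinate of a point of $\Omega$ has absolute value at most $d^2/\lambda_{d+1-i}$. The corresponding box has the required volume. ∎

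Let $L\ge\log K$ be an integer that exceeds a large absolute constant and satisfies $L\ll\log K$. We may assume that $G$ is generated by $A$. Give its compact dual $\widehat G$ the Haar probability measure. Take $X,Z$ as in (6). By (E1) and Corollary 12,
$$\mathbb H(U_A+S_sZ)\le\log|A|+O(L\log s)\qquad(s\ge2).\tag{7}$$

**A large set of almost-periods.** Let $n=L^{12}$. Let $\mu$ be the law of $S_nZ$, let $\mu_x$ be its translate by $x$, and let $\nu$ be the law of $X+S_nZ$. By Corollary 12 and concavity,
$$\mathbb E_{x\sim X}D_{\rm KL}(\mu_x\|\nu)=\Delta(X,S_nZ)\le\Delta(Z,S_nZ)\le L^{-10}.$$
Let $A'$ be the set of $x\in\operatorname{supp}X$ for which this divergence is at most $2L^{-10}$. Then $\mathbb P(X\in A')\ge1/2$, so
$$\mathbb H(X)\le\log2+\tfrac12\log|A'|+\tfrac12\log|A|.$$
By (6), $|A'|\ge e^{-O(L)}|A|$. Put $B=A'-A'$. By Ruzsa's lemma, $e^{O(L)}$ translates of $B$ cover $A$. It therefore suffices to place $B$ in a coset progression of rank $O(L)$ and volume $e^{O(L\log L)}|A|$.

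Pinsker's inequality gives $\|\mu_b-\mu\|_1\le4L^{-5}$ for $b\in B$. Let
$$\Gamma=\{\gamma\in\widehat G:|\widehat\mu(\gamma)|\ge1/2\}.$$
Define $\theta:G\to(-\frac12,\frac12]^\Gamma$ by $\gamma(x)=e^{2\pi i\theta(x)_\gamma}$. Since $|\gamma(b)-1|\,|\widehat\mu(\gamma)|\le\|\mu_b-\mu\|_1$, we have
$$\|\theta(b)\|_\infty\le2L^{-5}\qquad(b\in B).\tag{8}$$

**The Bohr set is small.** Put $\mathcal B=\{x:\|\theta(x)\|_\infty\le1/10\}$, and let $\sigma$ be the law of $U_A+S_{nL^2}Z$. By (7),
$$\int|\widehat\sigma|^2=\|\sigma\|_2^2\ge e^{-\mathbb H(\sigma)}\ge e^{-O(L\log L)}/|A|.$$
Characters outside $\Gamma$ contribute at most $4^{-L^2}/|A|$, which is less than a tenth of the integral. So for $x\in\mathcal B$,
$$\sum_y\sigma(y)\sigma(y+x)=\int|\widehat\sigma(\gamma)|^2\operatorname{Re}\gamma(x)\,d\gamma\ge\big(0.9\cos(\pi/5)-0.1\big)\|\sigma\|_2^2\ge\tfrac12\|\sigma\|_2^2.$$
The left side sums to $1$ over $x\in G$. Therefore
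$$|\mathcal B|\le e^{O(L\log L)}|A|.\tag{9}$$

**Lifting to a lattice.** Let $H=\{x:\theta(x)=0\}$, a finite subgroup. Put $E=\theta(B)$, and let $\Lambda\subset\ell^\infty(\Gamma)$ be the group generated by $E$. Let $\Omega$ be the closed ball of radius $1/10$ in the finite-dimensional span of $\Lambda$.

For each $v\in\Lambda$ there is $x\in G$, unique modulo $H$, with $\theta(x)\equiv v\pmod1$. This defines a homomorphism $\psi:\Lambda\to G/H$ with $\psi(\theta(b))=b+H$ for $b\in B$. It maps $\Lambda\cap\Omega$ injectively into $\mathcal B/H$. Thus
$$|B|\le|H||E|\le|H||\Lambda\cap\Omega|\le|\mathcal B|.\tag{10}$$
In particular $\Lambda$ is discrete, so it is a lattice of some rank $d$.

**The rank is $O(L)$.** Put $t=\min\{d,L^2\}$. Since $E$ generates $\Lambda$, it contains $v_1,\dots,v_t$ that are independent in $\Lambda/2\Lambda$. Write $sE$ for the $s$-fold sumset, and note that $0\in E$. For $s\ge L^2$, the elements
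$$2u+\sum_{i\le t}\epsilon_iv_i\qquad(u\in sE,\ \epsilon_i\in\{0,1\})$$
are distinct and lie in $3sE$. Hence $|3sE|\ge2^t|sE|$.

By (8), $L^4E\subset\Lambda\cap\Omega$. So (9) and (10) give
$$2^{t\lfloor\log_3L^2\rfloor}\le\frac{|L^4E|}{|E|}\le\frac{|\mathcal B|}{|B|}\le e^{O(L\log L)}.$$
Thus $t\ll L$. As $L$ is large, this forces $d=t\ll L$.

If $d=0$, then $B\subset H$ and we are done. Otherwise apply Lemma 14, map the resulting progression to $G/H$ by $\psi$, and take its preimage in $G$. This is a coset progression of rank $O(L)$ containing $B$. Its volume is at most $(3d^4)^d|\mathcal B|\le e^{O(L\log L)}|A|$. ∎

## 7. Proof of Theorem 3

We use two consequences of known results on lattices. Determinants are taken in the linear span, and $\det\{0\}=1$.

**Fact A.** *A Euclidean lattice $\Gamma$ of rank at most $r$ satisfies*
$$\sum_{v\in\Gamma}e^{-|v|^2}\le e^{O(r)}\max_{\Gamma'\le\Gamma}\frac1{\det\Gamma'}.$$

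*Proof.* We use the canonical filtration of $\Gamma$ [RS, §2]. Its successive quotients are $\alpha_i\Lambda_i$, where the $\alpha_i$ increase and each $\Lambda_i$ has determinant $1$ and no sublattice of smaller determinant. The Gaussian sum for $\Gamma$ is at most the product of the sums for these quotients.

If $\Lambda_i$ has rank $d_i$, its covering radius is $O(\sqrt{d_i})$. This is deduced in [RS, §6] from the slicing conjecture, now a theorem of Klartag and Lehec [KL].

If $\alpha_i\le1$, every $y$ in the Voronoi cell of $v\in\alpha_i\Lambda_i$ therefore satisfies $|y|^2/2\le|v|^2+O(d_i)$. Integrating $e^{-|y|^2/2}$ bounds the sum for this quotient by $e^{O(d_i)}\alpha_i^{-d_i}$. If $\alpha_i>1$, monotonicity bounds it by $e^{O(d_i)}$. Finally, $\prod_{\alpha_i\le1}\alpha_i^{d_i}$ is the determinant of a member of the filtration. ∎

**Fact B.** *For large even $n$ there is a lattice $\Lambda\subset\mathbb R^n$ of determinant $1$ whose nonzero vectors have length $\gg\sqrt n$, and whose sublattices of rank $n/2$ have determinant at least $e^{-O(n)}n^{n/8}$.*

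*Proof.* By Thunder's mean value formula [Th] (see also [SW]) and Stirling's formula, a random lattice of determinant $1$ has on average $t^nn^{-j(n-j)/2}e^{O(jn)}$ primitive sublattices of rank $j$ and determinant at most $t$. Apply Markov's inequality with $j=1$ and $j=n/2$. ∎

**The example.** Take such a $\Lambda$, write $B(t)$ for the Euclidean ball of radius $t$, and set
$$\rho=n^{5/8},\qquad A=\Lambda\cap B(\rho).$$
By taking differences, every ball of radius $\rho/2$ contains at most $|A|$ lattice points. Averaging over centres gives $|A|\ge e^{-O(n)}n^{n/8}$. Covering $B(2\rho)$ by $9^n$ such balls gives $|A+A|\le9^n|A|$.

Suppose $F\ge n$, and suppose that $e^F$ translates of a progression $P\subset\mathbb R^n$ cover $A$, where $P$ has rank $r\le F$ and $|P|\le e^F|A|$. We show that $F\gg n\log n$.

Write $P=\varphi(Q\cap\mathbb Z^r)$, where $\varphi$ is linear and $Q=\prod[-N_i,N_i]$. Put $M=\prod N_i$.

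**Claim.** *If $S\subset2Q\cap\mathbb Z^r$ and $|S|\ge e^{-O(F)}M$, then some $S'\subset S-S$ satisfies*
$$|S'|\ge e^{-O(F)}M,\qquad\varphi(S')\subset\Lambda\cap B(4\rho),\qquad|\varphi(S')|\ge e^{-O(F)}|A|.$$

Some translate of $P$ contains a set $A'\subset A$ with $|A'|\ge e^{-F}|A|$. Then $|P+P+A'|\le3^r|P|\le e^{O(F)}|A'|$. So $e^{O(F)}$ translates of $A'-A'$ cover $P+P\supset\varphi(S)$. Take the largest part of $S$ that maps into one translate, and subtract one of its elements. This gives $S'$ with the first two properties.

For the third, add a fibre of $\varphi$ in $2Q\cap\mathbb Z^r$ to a set of representatives for $P$ in $Q\cap\mathbb Z^r$. The sums are distinct points of $3Q\cap\mathbb Z^r$. Hence each fibre has at most $7^rM/|P|\le e^{O(F)}M/|A|$ points, which proves the claim.

**A dense sublattice.** Define two Euclidean norms on $\mathbb R^r$ by
$$|a|_0^2=\sum a_i^2/N_i^2,\qquad|a|_1^2=|a|_0^2+n\rho^{-2}|\varphi(a)|^2.$$
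Apply the claim to $S=Q\cap\mathbb Z^r$. It shows that the lattice $\mathbb Z^r\cap\varphi^{-1}(\Lambda)$ has at least $e^{-O(F)}M$ points with $|a|_1^2\le20F$. By Fact A, it has a sublattice $\Gamma'$ with
$$\det\nolimits_0\Gamma'\le\det\nolimits_1\Gamma'\le e^{O(F)}/M.\tag{11}$$
Let $W$ be the span of $\Gamma'$.

*Case 1: $\dim\varphi(W)\le n/2$.* By Vaaler's theorem [Va], central sections of the unit cube have volume at least $1$. So $Q\cap W$ has volume at least $1$ in the norm $|\cdot|_0$. Averaging over its translates and taking differences, (11) gives $|\Gamma'\cap2Q|\ge e^{-O(F)}M$.

By the claim, $\varphi(W)$ contains at least $e^{-O(F)}n^{n/8}$ points of $\Lambda\cap B(4\rho)$. These points are $\gg\sqrt n$ apart, so a packing bound allows at most $e^{O(n)}n^{n/16}$ of them. Hence $F\gg n\log n$.

*Case 2: $\dim\varphi(W)>n/2$.* Choose a set $I$ of coordinates such that the projection $W\to\mathbb R^I$ is an isomorphism. Let $u_i\in W$, for $i\in I$, be the preimages of the standard basis. Then $\Gamma'$ has some finite index $t$ in $\bigoplus\mathbb Zu_i$.

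Let $\mathcal G$ be the Gram matrix of the vectors $\sqrt n\rho^{-1}N_i\varphi(u_i)$. The Gram matrix of the $N_iu_i$ for $|\cdot|_1$ is at least $\mathrm{Id}+\mathcal G$ in the positive semidefinite order. By (11),
$$t\det(\mathrm{Id}+\mathcal G)^{1/2}\le e^{O(F)}.$$

Choose $I'\subset I$ of size $n/2$ such that the $\varphi(u_i)$, $i\in I'$, are independent. The corresponding principal minor of $\mathcal G$ is at most $\det(\mathrm{Id}+\mathcal G)$. Also, $\Gamma'$ meets $\bigoplus_{i\in I'}\mathbb Zu_i$ in a subgroup of index at most $t$. The image of this subgroup is a sublattice of $\Lambda$ of rank $n/2$ and determinant at most
$$e^{O(F)}(\rho/\sqrt n)^{n/2}=e^{O(F)}n^{n/16}.$$
Fact B again gives $F\gg n\log n$.

**Transfer to $\mathbb Z$.** Fix $F=c'n\log n$, with $c'$ small enough that no such covering exists in $\mathbb R^n$. Using coordinates in a basis of $\Lambda$, define $\pi_s:\Lambda\to\mathbb Z$ by $\pi_s(x)=\sum x_is^i$. For large $s$ this map is injective on $A$, so $\pi_s(A)$ has doubling at most $9^n$.

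Suppose that $\pi_s(A)$ has a covering with parameter $F$ for infinitely many $s$. After discarding zero generators, all side lengths are bounded by $e^F|A|$. So, along a subsequence, the following data are constant:

* the rank, the side lengths and the number of translates;
* the translate and the coefficient vector assigned to each point of $A$;
* the pairs of coefficient vectors that represent the same element of the progression.

Let $\mathcal V$ be the space of rational sequences modulo finitely supported ones. The subsequence defines an injective homomorphism $\pi:\Lambda\to\mathcal V$ and a covering of $\pi(A)$ with parameter $F$. Choose a $\mathbb Q$-linear map $\mathcal V\to\mathbb R^n$ that is a left inverse of $\pi$. Applying it gives a covering of $A$ with parameter $F$, a contradiction.

Taking $n$ to be the largest even integer with $9^n\le K$ proves Theorem 3. ∎

## References

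[Ba] W. Banaszczyk, *New bounds in some transference theorems in the geometry of numbers*, Math. Ann. 296 (1993).

[Bu] B. Bukh, *Sums of dilates*, Combin. Probab. Comput. 17 (2008).

[Fr] G. A. Freiman, *Foundations of a Structural Theory of Set Addition*, AMS, 1973.

[GGMT1] W. T. Gowers, B. Green, F. Manners, T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025); arXiv:2311.05762.

[GGMT2] W. T. Gowers, B. Green, F. Manners, T. Tao, *Marton's conjecture in abelian groups with bounded torsion*, arXiv:2404.02244.

[GMT] B. Green, F. Manners, T. Tao, *Sumsets and entropy revisited*, arXiv:2306.13403.

[GR] B. Green, I. Z. Ruzsa, *Freiman's theorem in an arbitrary abelian group*, J. London Math. Soc. 75 (2007).

[vHK] P. van Hintum, P. Keevash, *Sharp bounds for a discrete analogue of John's theorem*, Combin. Probab. Comput. 33 (2024).

[KL] B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).

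[LR] S. Lovett, O. Regev, *A counterexample to a strong variant of the polynomial Freiman–Ruzsa conjecture in Euclidean space*, Discrete Analysis 2017:8; arXiv:1612.03332.

[Pe] G. Petridis, *New proofs of Plünnecke-type estimates for product sets in groups*, Combinatorica 32 (2012).

[Ra] R. Raghavan, *Improved bounds for the Freiman–Ruzsa theorem*, arXiv:2512.11217.

[RS] O. Regev, N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024); arXiv:1611.05979.

[Sa] T. Sanders, *The structure theory of set addition revisited*, Bull. Amer. Math. Soc. 50 (2013).

[Sh] I. D. Shkredov, *Energies and structure of additive sets*, arXiv:1405.3132.

[SW] U. Shapira, B. Weiss, *A volume estimate for the set of stable lattices*, arXiv:1408.1248.

[Th] J. L. Thunder, *Higher-dimensional analogs of Hermite's constant*, Michigan Math. J. 45 (1998).

[TV] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

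[Va] J. D. Vaaler, *A geometric inequality with applications to linear forms*, Pacific J. Math. 83 (1979).
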